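\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\def\GL{\mathrm{GL}}
\def\eqasdim{\textrm{-eq-asdim}\,}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\F{{\mathbb F}}
\def\bD{{\mathbb D}}
\def\bS{{\mathbb S}}
\def\cF{{\mathcal F}}
\def\cN{{\mathcal N}}
\def\cR{{\mathcal R}}
\def\cA{{\mathcal A}}
\def\vcyc{{\mathcal{VC}\mathrm{yc}}}
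\def\bX{{\overline X}}
\def\eps{\varepsilon}

\title{Equivariant asymptotic dimension of linear groups\\ acting on Euclidean retracts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph{Abstract.}
We prove that uniform lattices in semisimple Lie groups with finite centre, right-angled Artin groups and Coxeter groups act on compact Euclidean retracts with finite equivariant asymptotic dimension with respect to virtually cyclic subgroups. In other words, the actions are finitely $\vcyc$-amenable. For these groups this answers a question of Bartels, for which the known examples were the hyperbolic groups.

If the Hilbert cube is allowed in place of a Euclidean retract, the same holds for all finitely generated discrete subgroups of $\GL_n(\R)$ and for mapping class groups, and the property passes to direct products.

\paragraph{Mathematics Subject Classification (2020).} 20F65 (18F25, 22E40, 54C55, 57S17).

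\paragraph{Keywords.} Equivariant cover, finitely $\cF$-amenable action, Euclidean retract, lattice, Farrell--Jones conjecture.

\section*{Introduction}

A \emph{Euclidean retract} is a compact space that embeds as a retract of some $\R^k$; equivalently, it is a compact absolute retract (AR) of finite dimension. If a group $G$ acts on a Euclidean retract with finite equivariant asymptotic dimension with respect to a family $\cF$, then it satisfies the Farrell--Jones conjecture relative to $\cF$ \cite{BLR2,BL1}. The family of interest is $\vcyc$, that of virtually cyclic subgroups. Bartels, L\"uck, and Reich found such actions for hyperbolic groups \cite{BLR1}. Later applications of the criterion either enlarged the family \cite{Bar17,BB} or replaced the action by a sequence of homotopy actions \cite{BL2}.

Sawicki \cite[Section 1.3]{Saw} located the difficulty. In the usual compactifications of a group, finitely generated infinite abelian subgroups fix points at infinity, and so they have to belong to $\cF$. He pointed out that already $\Z^2$ is a problem, and he raised the question of direct products. In his ICM address, Bartels \cite[Section 2]{Bar18} asked which groups have finitely $\vcyc$-amenable actions on Euclidean retracts, and which groups act on Euclidean retracts with virtually cyclic isotropy groups. For both questions he knew only hyperbolic examples, and the case of $\Z^2$ was left undecided.

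We show that flats are no obstruction, even for lattices of higher rank. Call a subgroup of $\GL_n(\R)$ \emph{neutral} if it is virtually nilpotent and all eigenvalues of its elements have modulus one.

\begin{thmA}[Theorem \ref{thm:ER} and Corollary \ref{cor:ER}]
Every finitely generated discrete subgroup of $\GL_n(\R)$ acts on a Euclidean retract with finite equivariant asymptotic dimension with respect to the family of virtually cyclic and neutral subgroups. Consequently, each of the following groups $G$ acts on a Euclidean retract $Y$ with virtually cyclic isotropy groups and $\vcyc\eqasdim G\times Y<\infty$:
\begin{itemize}
\item finitely generated discrete groups of semisimple real matrices;
\item uniform lattices in connected semisimple Lie groups with finite centre;
\item groups that virtually embed in a finitely generated right-angled Artin group, for example all finitely generated Coxeter groups.
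\end{itemize}
\end{thmA}

Neutral subgroups can be removed as well if the space is allowed to have infinite dimension. The dimension of the coverings remains bounded.

\begin{thmB}[Theorem \ref{thm:AR}]
Finitely generated discrete subgroups of $\GL_n(\R)$, such as $\GL_n(\Z)$, and mapping class groups act on the Hilbert cube with finite equivariant asymptotic dimension with respect to $\vcyc$. The class of groups with such an action is closed under direct products.
\end{thmB}

The proof has two independent halves. Section \ref{s:covers} reduces the problem to a question about isotropy groups. Let $\bX$ be the maximal Satake compactification of the symmetric space of $\mathrm{SL}_n(\R)$.

\begin{thmC}[Theorem \ref{thm:isotropy}]
Let $G\leq\GL_n(\R)$ be discrete, and let $Y$ be a finite-dimensional compact metrisable $G$-space with a $G$-map to $\bX$. If all isotropy groups of $Y$ belong to a virtually closed family $\cF$, then $\cF\eqasdim G\times Y<\infty$.
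\end{thmC}

Its proof uses the contraction argument of Farrell and Jones \cite{FJ} and the greedy construction of long coverings due to Kasprowski and R\"uping \cite{KR}; see \cite{Bar17,EFR,HiWu} for related constructions. The lack of cocompactness is handled by an equivariant compactification that does not raise dimension, in the spirit of \cite{Meg}.

Section \ref{s:flows} constructs the spaces. Here the closest earlier work is that of Winges \cite{Win}, who recast the Farrell--Hsiang method \cite{FH} in terms of Oliver's fixed-point-free actions of finite groups on contractible complexes \cite{Ol75}. His spaces change with the scale. This is unavoidable for finite complexes, on which a subgroup of finite index acts trivially. We combine infinitely many Oliver complexes in a single space of finite dimension. To do so we equip the space with a flow and insert each new complex only along the fixed set of the flow, which we manage to keep one-dimensional. The construction is inspired by Wilson's plugs \cite{Wil} and Asimov's round handles \cite{Asi}.

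In Section \ref{s:linear} the flow is coupled to $\bX$ by a Busemann cocycle, which gives Theorems A and B. Appendix \ref{s:oliver} bounds the dimension of Oliver's complexes in terms of the rank of the finite group.

\section{Long coverings -- reduction to isotropy groups}\label{s:covers}

\subsection{Definition}

Throughout, $G$ is a countable group, spaces are separable and metrisable, and maps are continuous. A \emph{family} of subgroups is closed under conjugation and under passing to subgroups. It is \emph{virtually closed} if it is also closed under passing to overgroups of finite index. We use \cite{Eng} for dimension theory and \cite{Bor} for retracts.

It will be convenient to index coverings by $G$-sets.

\begin{defi}
An \emph{$\cF$-system} in a $G$-space is a collection $(U_\lambda)_{\lambda\in\Lambda}$ of open sets, where $\Lambda$ is a $G$-set with stabilisers in $\cF$ and $gU_\lambda=U_{g\lambda}$. Its \emph{multiplicity} is the largest number of indices $\lambda$ such that the sets $U_\lambda$ share a point.

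Let $Y$ be a $G$-space, not necessarily compact, and let $1\in S\subseteq G$ be finite. An $\cF$-system in $G\times Y$, with the diagonal action, is \emph{$S$-long} if every set $gS\times\{y\}$ lies in one of its members. We write $\mult_\cF(Y)$ for the least $k\leq\infty$ such that $S$-long $\cF$-systems of multiplicity at most $k$ exist for all $S$.
\end{defi}

In a system of finite multiplicity, the stabiliser of a non-empty set $U_\lambda$ contains that of $\lambda$ with finite index. By \cite[Theorem 2.4]{Saw}, for virtually closed $\cF$ one need not require distinct translates of a member of a covering to be disjoint. Hence, for compact $Y$ and virtually closed $\cF$,
\[\cF\eqasdim G\times Y=\mult_\cF(Y)-1.\]

The next lemma is a variant of \cite[Theorem 1.9]{Saw}.

\begin{lem}\label{lem:union}
If $Y$ is the union of invariant subsets $Y_1,\dots,Y_k$, then $\mult_\cF(Y)\leq\sum_i\mult_\cF(Y_i)$.
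\end{lem}
\begin{proof}
Fix a metric on $Y$, with the convention $d(y,\emptyset)=\infty$. For $O$ open in $Y_i$, the set $\widetilde O=\{y\in Y\mid d(y,O)<d(y,Y_i\setminus O)\}$ is open and contains $O$. If $y$ lies in finitely many sets $\widetilde O$, then a point of $Y_i$ that nearly realises $d(y,Y_i)$ lies in all the corresponding sets $O$. Given an $\cF$-system $(U_\lambda)$ in $G\times Y_i$, put $O_\lambda=\{y\mid(1,y)\in U_\lambda\}$. The sets $\{(g,y)\mid g^{-1}y\in\widetilde O_{g^{-1}\lambda}\}$ contain the sets $U_\lambda$ and form an $\cF$-system in $G\times Y$ of the same multiplicity. Now take the union over $i$.
\end{proof}

Systems can be pulled back along a homomorphism $G'\to G$; the family is then replaced by the family of subgroups with image in $\cF$. In the other direction, for $H\leq G$ and an $H$-space $Y$ we have the coinduced $G$-space $\Map_H(G,Y)\cong Y^{H\backslash G}$, and evaluation at $1$ is an $H$-map from it to $Y$.

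\begin{lem}\label{lem:index}
If $H$ has finite index in $G$ and $\cF$ is a family in $G$, then
$\mult_\cF(\Map_H(G,Y))\leq[G:H]\cdot\mult_{\cF|H}(Y)$.
\end{lem}
\begin{proof}
Choose a left $H$-map $\tau\colon G\to H$. Given $S$, there is a finite $S'\subseteq H$ with $\tau(gS)\subseteq\tau(g)S'$ for all $g$. Pull back an $S'$-long system from $H\times Y$ by $\tau$ and the evaluation. The $G$-translates of the resulting sets, indexed by $G\times_H\Lambda$, form the required system.
\end{proof}

\subsection{The Satake compactification}

For $1\leq j\leq n$ let $Q_j$ be the space of positive semidefinite quadratic forms of trace one on $\bigwedge^j\R^n$. An element $g\in\GL_n(\R)$ acts on $Q_j$ by composing with $\bigwedge^jg^{-1}$ and rescaling. A positive definite form on $\R^n$ induces a point of $\prod_jQ_j$, and $\bX$ is the closure of the set of such points. The formulae
\[\beta_j(g,x)=\log\tr\big(x_j\circ{\textstyle\bigwedge^j}g^{-1}\big),\qquad x=(x_1,\dots,x_n)\in\bX,\]
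define continuous cocycles: $\beta_j(gh,x)=\beta_j(g,hx)+\beta_j(h,x)$.

Given a division of $\{1,\dots,n\}$ into consecutive blocks, let $A$ be the group of positive block scalar matrices, $N$ the group of block upper triangular matrices with identity diagonal blocks, and $K$ the group of block diagonal orthogonal matrices. Then $P=ANK$ is a closed amenable group, and $A$ commutes with $K$.

\begin{lem}\label{lem:satake}
\begin{enumerate}[label={(\alph*)}]
\item $\bX$ is homeomorphic to a closed ball.
\item $\bX$ consists of finitely many locally closed orbits, each of the form $\GL_n(\R)/P$ with $P$ as above.
\item If $gx=x$, the eigenvalues $\lambda_1,\dots,\lambda_n$ of $g$ can be ordered so that $\beta_j(g,x)=-2\sum_{i>n-j}\log|\lambda_i|$ for all $j$.
\end{enumerate}
\end{lem}
\begin{proof}
This is classical \cite{GJT}, and we only recall the coordinates. A diagonal form with entries $a_1\leq\dots\leq a_n$ gives a point $x(t)$, where $t_i=a_i/a_{i+1}$. Its components are proportional to diagonal forms whose entries are monomials in $t$, one of them equal to $1$. So $x(t)$ is defined for $t\in[0,1]^{n-1}$, and every point of $\bX$ equals $\kappa x(t)$ for some $\kappa\in\mathrm O(n)$. The number $t_i$ is the ratio of the two largest eigenvalues of $x(t)_{n-i}$, and $\kappa$ fixes $x(t)$ exactly when it preserves $\R^i$ for all $i$ with $t_i<1$.

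Let $\mu(t)$ be the traceless diagonal matrix with $\mu_{i+1}-\mu_i=1-t_i$. By the above, $\kappa x(t)\mapsto\kappa\mu(t)\kappa^{-1}$ identifies $\bX$ with the set of traceless symmetric matrices whose consecutive eigenvalues differ by at most $1$. This set is radially homeomorphic to a ball.

The points $\kappa x(t)$ with a given set $\{i\mid t_i=0\}$ form one orbit. For $t\in\{0,1\}^{n-1}$ the stabiliser of $x(t)$ is the group $P$ whose blocks are separated by the zeros of $t$, and (c) is a direct computation at this point. The cocycle identity carries (c) to the rest of the orbit.
\end{proof}

\subsection{Coverings for actions of Lie groups}

In this subsection a second countable Lie group $L$ acts from the right on a locally compact space $\Omega$ of dimension at most $d$. The action need not be free. Fix a left Haar measure $\mu$ and a compact symmetric neighbourhood $B$ of $1\in L$. A closed subset $F$ of an invariant subspace $Y\subseteq\Omega$ is \emph{thick} if $F\subseteq F^\circ B$, where the interior is taken in $Y$.

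\begin{lem}\label{lem:thick}
The space $\Omega$ is a union of $(d+1)(\dim L+1)$ invariant subspaces $Y$ with the following property: whenever a closed subset of $Y$ lies in an open subset of $Y$, there is a thick closed set between them.
\end{lem}
\begin{proof}
The union $\Omega_k$ of the $k$-dimensional orbits is locally closed, because the dimension of stabilisers is upper semicontinuous. We will split it into $d+1$ parts.

First we recall the construction of local cross-sections. Let $\omega\in\Omega_k$, and let $\mathfrak v$ be a complement to the Lie algebra of its stabiliser. Convolving continuous functions on $\Omega$ with test functions on $L$ gives functions with continuous derivatives along the orbits. A vector annihilating all of them at $\omega$ is tangent to the stabiliser. So there is such a function $f\colon\Omega\to\R^k$ whose derivative at $\omega$ is invertible on $\mathfrak v$. By the implicit function theorem with parameters, $(t,v)\mapsto t\exp v$ is an open embedding $T\times Q\to\Omega_k$, where $T$ is a neighbourhood of $\omega$ in $\Omega_k\cap f^{-1}(f(\omega))$ and $Q$ is a small open ball in $\mathfrak v$. By invariance of domain, each $\{t\}\times Q$ is open in the homogeneous space $tL$.

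Let $Y'\subseteq\Omega_k$ be invariant, with $\dim Y'\leq j$ and $j\geq0$. It suffices to find an invariant $Y''\subseteq Y'$ with $\dim Y''\leq j-1$ such that $Y=Y'\setminus Y''$ has the required property. In a chart, $Y'$ becomes $(Y'\cap T)\times Q$. If this set is non-empty, then $\dim(Y'\cap T)\leq j-k$ by Morita's product formula \cite{Mor}. We can therefore choose countably many compact boxes $\overline O\times Q'$, with $O$ open in some $T$ and $Q'\subseteq Q$ a closed ball, such that the sets $O\times\operatorname{int}Q'$ form a basis of $\Omega_k$ and
\[\dim\big((Y'\cap\partial O)\times Q'\big)\leq j-1.\]
Let $Y''$ be the union of the orbits meeting one of the sets $Y'\cap\partial O$. It is the union of the translates of the displayed closed subsets of $Y'$ by a countable dense subset of $L$. By the countable sum theorem, $\dim Y''\leq j-1$.

Each box meets $Y$ in $(Y\cap O)\times Q'$, which is thick. Suppose that $F$ is closed in $Y$ and lies in an open set $V\subseteq\Omega_k$. The open set $U=\Omega_k\setminus(\overline F\setminus V)$ contains $Y$ and $V$. As $U$ is locally compact, $\overline F\cap U$ can be covered by a family of boxes contained in $V$ that is locally finite in $U$. Their union meets $Y$ in the required thick closed set.
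\end{proof}

\begin{prop}\label{prop:lie}
Let $C\supseteq B$ be compact and symmetric, and let $m>\mu(C^4)/\mu(B)$ be an integer. For every open covering of $\Omega$ there are open sets $W^c_i$, each contained in a member of the covering, where $i\in\N$ and $c$ takes $m(d+1)(\dim L+1)$ values, such that
\begin{enumerate}[label={(\alph*)}]
\item the sets $W^c_iB^3$ cover $\Omega$;
\item for each $c$, the sets $W^c_iC$ are pairwise disjoint.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that the covering $(V_i)_{i\in\N}$ is locally finite. Choose a closed covering by sets $V_i'\subseteq V_i$. It is enough to cover one subspace $Y$ from Lemma \ref{lem:thick} using $m$ values of $c$.

We define thick closed sets $F^c_i\subseteq Y$ for $1\leq c\leq m$, in the lexicographic order of $(c,i)$. Choose $F^c_i$ to contain the closed set
\[(V_i'\cap Y)\setminus\Big(\bigcup_{b<c}\bigcup_j(F^b_j)^\circ B^3\ \cup\ \bigcup_{j<i}(F^c_j)^\circ C^3\Big)\]
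and to lie in the set
\[(V_i\cap Y)\setminus\Big(\bigcup_{b<c}\bigcup_jF^b_jB^2\ \cup\ \bigcup_{j<i}F^c_jC^2\Big).\]
The second set is open by local finiteness, and it contains the first by thickness. For fixed $c$ the sets $F^c_iC$ are pairwise disjoint.

Suppose that $y\in Y$ lies in none of the sets $F^c_iB^3$. Since $y$ lies in some $V'_i$, for each $c$ there is $l_c\in C^3$ with $yl_c\in\bigcup_jF^c_j$. For $b<c$ we have $l_c\notin l_bB^2$. Thus $l_1B,\dots,l_mB$ are disjoint subsets of $C^4$, contrary to the choice of $m$.

For fixed $c$, the sets $F^c_iC$ form a locally finite family of disjoint closed subsets of $Y$. Let $O^c_i\subseteq\Omega$ consist of the points strictly closer to $F^c_iC$ than to the union of the others. These are disjoint open sets, and $O^c_i\supseteq F^c_iC$. Put $W^c_i=\{\omega\in V_i\mid\omega C\subseteq O^c_i\}$.
\end{proof}

\subsection{The isotropy theorem}

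Let $G\leq\GL_n(\R)$ be discrete and let $P=ANK$ be as above. Let $Y$ be a locally compact finite-dimensional $G$-space with isotropy groups in $\cF$, and let $\pi\colon Y\to\GL_n(\R)/P$ be a $G$-map. The space
\[E=\{(h,y)\in\GL_n(\R)\times Y\mid hP=\pi(y)\}\]
carries a free and proper left action of $G$ and a commuting right action of $P$.

\begin{prop}\label{prop:parabolic}
There is $k<\infty$ such that for every compact $C\subseteq P$ there is an $\cF$-system in $E$ of multiplicity at most $k$ with each set $eC$ contained in a member.
\end{prop}
\begin{proof}
The quotient map $q\colon E\to\Omega=G\backslash E$ is a covering, so $\Omega$ is locally compact and finite-dimensional. Call a $K$-invariant open set $V\subseteq\Omega$ \emph{small} if $q^{-1}(V)$ is the disjoint union of an $\cF$-system of $K$-invariant sets. Smallness passes to $K$-invariant open subsets, to disjoint unions, and to translates by $A$.

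Fix a $P$-invariant Riemannian metric on $P/K$. Write $|p|=d(K,pK)$ and $B_\rho=\{p\in P\mid|p|\leq\rho\}$. Write $A_R$ for the closed ball of radius $R$ in the vector group $A$. We may assume that $C=A_RN'K$, where $N'\subseteq N$ is compact and connected.

\emph{Step 1. There is a finite open covering $(V_c)$ of $\Omega$ such that all the sets $V_cB_1A_{4R}$ are small.}
Choose $\rho$ with $B_4A_{4R}\subseteq B_\rho$. Let $U$ be a relatively compact open neighbourhood of a point $(h,y)\in E$. Only finitely many $g\in G$ satisfy $gUB_\rho\cap UB_\rho\neq\emptyset$, and after shrinking $U$ they all fix $y$. The translates of $G_yUB_\rho$, indexed by $G/G_y$, are then disjoint, so $q(U)B_\rho$ is small. Apply Proposition \ref{prop:lie} to the pair $B_1\subseteq B_\rho$ and the covering by the sets $q(U)$, and put $V_c=\bigcup_iW^c_iB_3$. The number of these sets depends on $R$.

\emph{Step 2. Compactification.}
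Let $\cR$ be the Banach algebra of bounded continuous $K$-invariant functions $f\colon\Omega\to\R$ such that $\sup_\omega|f(\omega p)-f(\omega)|\to0$ as $p\to1$. The group $A$ acts continuously on $\cR$. For a finite open covering $(U_b)$ of $\Omega$ and $\eps>0$, choose continuous functions $u_b\colon\Omega\to[0,1]$ vanishing outside $U_b$, with $\max_bu_b=1$, and put
\begin{equation}\label{eq:psi}
\psi_b(\omega)=\max_{p\in B_\eps}\big(u_b(\omega p)-|p|/\eps\big).
\end{equation}
The maximum does not change if it is taken over all of $P$, so $|\psi_b(\omega p)-\psi_b(\omega)|\leq|p|/\eps$. Hence $\psi_b\in\cR$. Moreover, $\psi_b\geq0$, $\max_b\psi_b=1$, and $\psi_b$ vanishes outside $U_bB_\eps$.

\begin{claim}
There is $k_0$, depending only on $P$ and $\dim\Omega$, with the following property. For every finite $\Phi\subseteq\cR$ and $\eta>0$ there are finitely many non-negative $\psi\in\cR$ with pointwise maximum $1$, such that the sets $\{\psi>0\}$ have multiplicity at most $k_0$ and each $f\in\Phi$ oscillates by at most $\eta$ on each of them.
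\end{claim}

Indeed, choose $\eps\leq1$ and a finite open covering $(U_b)$ such that each $f\in\Phi$ oscillates by at most $\eta$ on each $U_bB_{4\eps}$. Apply Proposition \ref{prop:lie} to $B_\eps\subseteq B_{4\eps}$. The ratio $\mu(B_{16\eps})/\mu(B_\eps)$ is a ratio of volumes of Riemannian balls, so it is bounded for $\eps\leq1$. This bounds the number $k_0$ of values of $c$. Assign each $W^c_i$ to one set $U_b$ containing it, and let $U^c_b$ be the union of those assigned to $U_b$. Formula \eqref{eq:psi} for the finite covering $(U^c_bB_{3\eps})$ proves the claim.

Now take the functions $\psi_c$ given by \eqref{eq:psi} for the covering $(V_c)$ and $\eps=1$. In countably many steps, enlarge this set of functions to a countable set $\cR_0\subseteq\cR$ that is invariant under a countable dense subgroup of $A$ and contains functions as in the claim for every finite $\Phi\subseteq\cR_0$ and every rational $\eta>0$. The closed unital algebra generated by $\cR_0$ is separable and $A$-invariant. Its spectrum $\overline\Omega$ is a compact metrisable $A$-space. It comes with an $A$-equivariant, $K$-invariant map $\iota\colon\Omega\to\overline\Omega$ with dense image, and for any compatible metric
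\begin{equation}\label{eq:uniform}
\sup_\omega d\big(\iota(\omega p),\iota(\omega)\big)\to0\quad\text{as }p\to1.
\end{equation}
The functions from the claim give arbitrarily fine open coverings of $\overline\Omega$, and by density their multiplicity is at most $k_0$. Thus $\dim\overline\Omega<k_0$, whatever the value of $R$.

\emph{Step 3. Contraction.}
Apply Proposition \ref{prop:lie} to the action of $A$ on $\overline\Omega$, the pair $A_R\subseteq A_{4R}$, and the covering by the sets $\{\psi_c>0\}$. We can take $m=16^{\dim A}+1$. The resulting sets $O=WA_{4R}$ therefore have multiplicity at most some $k$ independent of $R$, and every set $\overline\omega A_R$ lies in one of them. Each $\iota^{-1}(O)$ is contained in some $V_cB_1A_{4R}$, so it is small.

By compactness there is $\delta>0$ such that the $\delta$-neighbourhood of every set $\overline\omega A_R$ lies in some $O$. By \eqref{eq:uniform} there is a neighbourhood $N_0$ of $1$ in $N$ such that every set $\omega A_RN_0K$ lies in some $\iota^{-1}(O)$. Choose $z\in A$ with $z^{-1}N'z\subseteq N_0$. Then $\omega Cz\subseteq(\omega z)A_RN_0K$, so every $\omega C$ lies in one of the small sets $\iota^{-1}(O)z^{-1}$. Split the preimages of these sets in $E$ as in the definition of smallness. Since $eA_RN'$ is connected and the pieces are $K$-invariant, $eC$ lies in a single piece.
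\end{proof}

\begin{thm}\label{thm:isotropy}
Let $G\leq\GL_n(\R)$ be discrete, and let $Y$ be a compact finite-dimensional $G$-space with isotropy groups in $\cF$ and with a $G$-map to $\bX$. Then $\mult_\cF(Y)<\infty$.
\end{thm}
\begin{proof}
By Lemmas \ref{lem:union} and \ref{lem:satake}, we may replace $Y$ by the preimage of one orbit. This puts us in the situation of Proposition \ref{prop:parabolic}. Fix a proper left-invariant metric on $\GL_n(\R)$. For $(g,y)\in G\times Y$ put
\[\rho(g,y)=d(g,\pi(y)),\qquad E_m(g,y)=\{(h,y)\in E\mid d(g,h)\leq m\},\]
where $\pi(y)$ is regarded as a coset. The function $\rho$ is continuous and $G$-invariant. The set $E_m(g,y)$ is compact, depends upper semicontinuously on $y$, and is non-empty if $\rho(g,y)\leq m$.

Given $S$, choose $\alpha>0$ with $d(1,s)\leq\alpha$ for $s\in S$. For each positive multiple $m$ of $\alpha$, let $(V^m_\lambda)$ be the system given by the proposition for $C_m=\{p\in P\mid d(1,p)\leq2m+2\alpha\}$. The sets
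\[U_{m,\lambda}=\{(g,y)\mid m-4\alpha<\rho(g,y)<m,\ E_m(g,y)\subseteq V^m_\lambda\}\]
form an $\cF$-system of multiplicity at most $4k$. To see that it is $S$-long, take $(g,y)$ and choose $m$ with $\alpha<m-\rho(g,y)\leq2\alpha$. For $s\in S$ we have $m-4\alpha<\rho(gs,y)<m$. All the sets $E_m(gs,y)$ lie in $E_{m+\alpha}(g,y)$, hence in one set $eC_m$, hence in one set $V^m_\lambda$.
\end{proof}

\section{Flows on Euclidean retracts -- reducing isotropy}\label{s:flows}

Flows are denoted by $\phi$. We say that a point \emph{moves} if its stabiliser under the flow is contained in $\Z\subseteq\R$. The purpose of this section is to prove the following.

\begin{thm}\label{thm:flow}
Let $G$ act simplicially on finite contractible complexes $Y_0,Y_1,\dots$ of uniformly bounded dimension. Then there is a Euclidean retract $D$ with commuting actions of $G$ and $\R$ such that for every $\xi\in D$ one of the following holds:
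\begin{enumerate}[label={(\roman*)}]
\item $\xi$ moves and has a finite $G$-orbit;
\item $\xi$ is fixed by the flow, and $G_\xi$ has a fixed point in every $Y_j$.
\end{enumerate}
\end{thm}

Fix an integer $d$ larger than the dimensions of all the $Y_j$. We will use without comment that mapping cylinders of maps between compact finite-dimensional ANRs, and unions of such spaces along closed ANR subspaces, are again compact finite-dimensional ANRs.

\subsection{Standard spaces}

Let $\bD$ be the unit ball in $\C^d$ and $\bS$ its boundary. These spaces, and all odd-dimensional spheres in the constructions below, carry the flow given by multiplication by $e^{2\pi it}$, unless stated otherwise.

\begin{defi}
A \emph{standard space} is a space with a flow of the form
\[M=M^\bullet\cup_{Z\times\bS}(Z\times\bD).\]
Here $Z$ is a finite, possibly empty, graph with the trivial flow, and $M^\bullet$ is a compact finite-dimensional ANR that contains $Z\times\bS$ as an invariant subspace and in which every point moves. An embedding of standard spaces respects the flows and both parts, and it is induced on $Z\times\bD$ by an inclusion of graphs.
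\end{defi}

The pair $(M,M^\bullet)$ is $(2d-1)$-connected, as it has cells only in dimensions $2d$ and $2d+1$. The key observation is that standard spaces can be glued along maps that are not equivariant, because a flow can be slowed down on one factor of a product while it keeps running on the other.

\begin{lem}\label{lem:attach}
Let $M$ and $M_1$ be standard, let $S\subseteq M_1^\bullet$ be an invariant compact polyhedron of dimension at most $d$, and let $f\colon S\to M$ be any map. Then $M$ embeds in a standard space that is homotopy equivalent to $M\cup_fM_1$.
\end{lem}
\begin{proof}
After a homotopy, $f(S)\subseteq M^\bullet$. Take $S\times S\times[0,1]$, $S\times M^\bullet\times[1,2]$ and $M$, and identify
\[(s,s',1)\sim(s,f(s'),1),\qquad(s,x,2)\sim x.\]
On the two products, use the flow $(\phi_t,\phi_{|u-1|t})$ at level $u\in[0,2]$. It respects the identifications. Every point at a level $u<2$ moves, because its first coordinate does. The resulting space deformation retracts onto $M$. It contains $S$ equivariantly, as the diagonal at level $0$, and the retraction restricts to $f$ on this copy. Glue $M_1$ to it along $S$.
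\end{proof}

We use the lemma to find standard substitutes for simplices. We will construct contractible standard spaces $W_0,\dots,W_d$ with face embeddings $W_{k-1}\to W_k$. For a finite ordered simplicial complex $K$ of dimension at most $d$, gluing one copy $W_\sigma$ of $W_{\dim\sigma}$ for each simplex $\sigma$ then gives a standard space $W(K)$ in which
\[W_\sigma\cap W_{\sigma'}=W_{\sigma\cap\sigma'},\qquad W_\emptyset=\emptyset.\]
Since the pieces are ARs with the same intersection pattern as the simplices, $W(K)$ is homotopy equivalent to $K$. The inductive step is as follows.

\begin{lem}\label{lem:blocks}
Put $W_0=\bD$ and $W_1=[0,1]\times\bD$. If $2\leq k\leq d$ and $W_0,\dots,W_{k-1}$ have been constructed, then $M=W(\partial\Delta^k)$ embeds in a contractible standard space $W_k$.
\end{lem}
\begin{proof}
We have $M\simeq S^{k-1}$. If $k$ is even, apply Lemma \ref{lem:attach} to $M_1=\bD$, an invariant subsphere $S=S^{k-1}\subseteq\bS$, and a homotopy equivalence $f$.

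If $k$ is odd, first add a loop to the graph $Z$, together with its product with $\bD$. This gives a standard space $M'\simeq S^{k-1}\vee S^1$. Let $M_1=M_1^\bullet=S^{k-2}\times D^2$, with the trivial flow on the disc $D^2$. Let $S=S^{k-2}\times\partial D^2$, and let $S_0=S^{k-2}\times\{*\}\subseteq S$. Define $f$ as the composition
\[S\to S/S_0\simeq S^{k-1}\vee S^1\simeq M'.\]
Then $M'\cup_fM_1\simeq M_1/S_0$ is contractible, and Lemma \ref{lem:attach} applies again.
\end{proof}

Each $W_k^\bullet$ is $(2d-2)$-connected. By induction on $k$ we can therefore choose maps $\Delta^k\to W_k^\bullet$ compatible with the faces, and likewise maps $W_k\to\Delta^k$. They assemble to maps
\[e\colon K\to W(K)^\bullet,\qquad r\colon W(K)\to K\]
with $e(\sigma)\subseteq W_\sigma$ and $r(W_\sigma)\subseteq\sigma$. An order-preserving action on $K$ induces an action on $W(K)$ that commutes with the flow, with $e$ and with $r$. A subgroup fixing a point of $W(K)$ fixes a point of $K$.

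\subsection{The plug}

A \emph{standard $G$-space} is a standard space with an action of a finite quotient of $G$ that commutes with the flow and is induced on $Z\times\bD$ by a simplicial action on $Z$. Its \emph{tiles} are the sets $\tau\times\bD$, where $\tau$ is a vertex or a closed edge of $Z$. We can make the tiles as small as we wish by subdividing $Z$ and replacing $\bD$ with a smaller concentric ball, the remaining shell being added to $M^\bullet$.

\begin{lem}\label{lem:plug}
There is a number $d'$ depending only on $d$ with the following property. Let $M$ be a standard $G$-space, and let $Y$ be a finite contractible simplicial $G$-complex of dimension less than $d$. Then there are a standard $G$-space $M'$, whose part $(M')^\bullet$ contains $M^\bullet$ with its two actions, and a $G$-map $p\colon M'\to M$ such that:
\begin{enumerate}[label={(\alph*)}]
\item $\dim M'\leq\max(\dim M,d')$;
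\item $p$ is the identity on $M^\bullet$, and $p^{-1}(M^\bullet)=M^\bullet$;
\item $M'$ is the union of $M^\bullet$ and of flow-invariant sets $\Pi_\tau$ with $p(\Pi_\tau)\subseteq\tau\times\bD$, and every tile of $M'$ lies in some $\Pi_\tau$;
\item there are a map $s\colon M\to M'$, equal to the identity on $M^\bullet$, with $s(\tau\times\bD)\subseteq\Pi_\tau$, and a homotopy $sp\simeq\mathrm{id}$ that is stationary on $M^\bullet$ and preserves every $\Pi_\tau$;
\item a subgroup of $G$ fixing a point in a tile of $M'$ fixes a point of $Y$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $K$ be the barycentric subdivision of the cell complex $Z\times Y$, with vertices ordered by the dimension of the cells, and let $\pr\colon K\to Z$ be the projection. Form a space $\Pi$ from
\[Z\times\bS,\qquad K\times\bS\times[0,1],\qquad W(K)^\bullet\times\bS\times[1,2],\qquad W(K)\]
by the identifications
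\[(k,v,0)\sim(\pr k,v),\qquad(k,v,1)\sim(e(k),v,1),\qquad(w,v,2)\sim w.\]
The flow is the usual one on $\bS$ and on $W(K)$, it is trivial on $K$, and on the factor $W(K)^\bullet$ at level $u\in[1,2]$ it is $\phi_{(u-1)t}$. The flow and the action of $G$ respect the identifications. Put $M'=M^\bullet\cup_{Z\times\bS}\Pi$. This is a standard $G$-space whose graph is that of $W(K)$, suitably subdivided. This gives (e). Only the finitely many models $W_0,\dots,W_d$ occur, which gives (a).

Define $p$ by
\[p(k,v,u)=\big(\pr((1-u)k+u\,re(k)),\ (1-u)v\big)\quad\text{for }u\leq1,\]
and by $p(w,v,u)=p(w)=(\pr r(w),0)$ on the last two pieces. The convex combination makes sense because $k$ and $re(k)$ lie in a common simplex. Let $K_\tau=\tau\times Y$, and let $\Pi_\tau\subseteq\Pi$ be the space built in the same way from $\tau$ and $K_\tau$. Then (b) and (c) hold.

As $Y$ is contractible, $K_\tau\times\bS\to\tau\times\bS$ is a homotopy equivalence. Hence $\Pi_\tau\simeq W(K_\tau)\simeq K_\tau$ is contractible, so $\Pi_\tau$ is an AR. Also $\Pi_\tau\cap\Pi_{\tau'}=\Pi_{\tau\cap\tau'}$ and $\Pi_\tau\cap M^\bullet=\tau\times\bS$. The map and the homotopy in (d), which need not be equivariant, are now obtained by extending first over the vertices and then over the edges.
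\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Start from $D_0=\bD$ with the trivial action of $G$. Given $D_j$, choose a metric $d_j$ on it, in such a way that $p_{j-1}$ is $1$-Lipschitz if $j>0$. Shrink the tiles of $D_j$ until their diameters are at most $2^{-j}$; from now on $D_j^\bullet$ refers to these tiles. Apply Lemma \ref{lem:plug} with $Y=Y_j$ to get $p_j\colon D_{j+1}\to D_j$. Let $D$ be the inverse limit, with projections $\pi_j$. It is a compact $G$-space, and it has finite dimension by (a).

\emph{The flow.} By (b), the spaces $D_0^\bullet\subseteq D_1^\bullet\subseteq\cdots$ are subspaces of $D$. Keep the flows on them, and let the flow fix all the other points. It commutes with $G$.

If $\xi\notin D_j^\bullet$, then $\pi_j$ maps the whole flow line of $\xi$ into one tile. This is clear if $\xi$ is fixed. Otherwise let $i>j$ be least with $\xi\in D_i^\bullet$. By (c), the flow line projects into a tile of $D_{i-1}$, and each bonding map takes tiles into tiles. Since tiles are invariant under the flow, we obtain $d_j(\pi_j\phi_t\xi,\phi_t\pi_j\xi)\leq2^{-j}$ for all $t$ and $\xi$. So for every $k$ the map $(t,\xi)\mapsto\pi_k\phi_t\xi$ is the uniform limit, as $j\to\infty$, of the continuous maps $(t,\xi)\mapsto p_k\cdots p_{j-1}\phi_t\pi_j\xi$. Thus the flow is continuous.

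The points of the sets $D_j^\bullet$ satisfy (i). Any other point projects into a tile of every $D_{j+1}$, so it satisfies (ii) by (e).

\emph{The space $D$ is an AR.} Let $f\colon S^i\to D$ be a map, and let $h_j\colon B^{i+1}\to D_j$ be an extension of $\pi_jf$ to the ball. Then $\pi_{j+1}f$ has an extension $h_{j+1}$ with $d_j(p_jh_{j+1},h_j)\leq2^{1-j}$. To get it, change $h_j$ by less than $2^{-j}$ so that it is radially constant on a thin collar of $S^i$. Then use $sh_j$ off the collar and the homotopy from (d) on the collar.

Iterate this. For each $k$ the maps $p_k\cdots p_{l-1}h_l$ converge uniformly as $l\to\infty$, and the limits define an extension $h\colon B^{i+1}\to D$ of $f$ with
\[d_j(\pi_jh,h_j)\leq2^{2-j}.\]
Taking $j=0$, we see that every sphere in $D$ is null-homotopic. Next, consider a basic neighbourhood $U=\{\xi'\mid d_k(\pi_k\xi',\pi_k\xi)<\eps\}$ of a point $\xi$, and choose $j\geq k$ with $2^{2-j}<\eps/2$. As $D_j$ is locally contractible, a sphere close enough to $\xi$ projects to one that bounds in the $\eps/2$-ball about $\pi_j\xi$. So it bounds in $U$. Thus $D$ is $i$-connected and locally $i$-connected for all $i$. A finite-dimensional compactum with these properties is an AR \cite[Chapter V]{Bor}.
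\end{proof}

\section{Actions of linear groups}\label{s:linear}

\subsection{Finite quotients}

A subgroup of $\GL_n(\C)$ is \emph{neat} if the eigenvalues of each element generate a torsion-free group. Every finitely generated subgroup of $\GL_n(\C)$ has a neat subgroup of finite index \cite[Theorem 6.11]{Rag}. A neat group is torsion-free, and all its subgroups have connected Zariski closure. Hence its virtually solvable subgroups are triangularisable over $\C$, and its virtually nilpotent subgroups are nilpotent.

\begin{lem}\label{lem:quotients}
Let $G\leq\GL_n(\C)$ be finitely generated and neat. Let $H\leq G$ be a finitely generated solvable subgroup that is neither cyclic nor unipotent. Then $G$ acts simplicially on a finite contractible complex of dimension at most $12n^2+6$ on which $H$ has no fixed point.
\end{lem}
\begin{proof}
After a conjugation, $H$ is upper triangular and $G\leq\GL_n(R)$ for a finitely generated, integrally closed ring $R\subseteq\C$. The group $R^\times$ is finitely generated \cite[Chapter 2]{Lang}. The group $\Delta\leq(R^\times)^n$ of diagonals of elements of $H$ is free abelian and non-trivial.

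Let $\ell>n$ be a prime such that $(R^\times)^n/\Delta$ has no $\ell$-torsion. Every $\delta\in\Delta\setminus\Delta^\ell$ has an entry $c$ that is not an $\ell$-th power in $R$, so $T^\ell-c$ is irreducible over the fraction field of $R$. By Hilbert's irreducibility theorem it remains irreducible under some specialisation of $R$ to a number field. By Chebotarev's theorem it then has no root modulo infinitely many primes of degree one. We obtain a homomorphism $R\to\F_q$, with $q$ prime, under which $c$ is not an $\ell$-th power. This gives a character $\Delta\to\Z/\ell$ that is non-trivial on $\delta$ and is induced by a character of the image of $H$ in $\GL_n(\F_q)$.

We claim that for infinitely many $\ell$ there are two reductions to prime fields such that the image of $H$ in $\GL_n(\F_q)\times\GL_n(\F_{q'})$ has non-cyclic Sylow $\ell$-subgroups.

If $\Delta$ has rank at least two, repeat the construction with an element of $\Delta\setminus\Delta^\ell$ killed by the first character. The image of $H$ then surjects onto $(\Z/\ell)^2$.

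If $\Delta$ is cyclic, then $H$ contains a unipotent element $u\neq1$. For infinitely many $\ell$ there is a homomorphism $R\to\F_\ell$ under which $u$ remains non-trivial: specialise to a number field and take split primes. Put $q'=\ell$. The $\ell$-part of the image of $u$ lies in a Sylow $\ell$-subgroup of the image of $H$. Our character is non-trivial on this subgroup and kills that element. If the subgroup were cyclic, the element would be an $\ell$-th power in it. This is impossible, since the element is non-trivial in $\GL_n(\F_\ell)$, whose Sylow $\ell$-subgroups have exponent $\ell$. The claim follows.

Using three primes $\ell$, we obtain a quotient $F$ of $G$, contained in a product of six groups $\GL_n(\F_q)$ with $q$ prime, in which the image of $H$ has non-cyclic Sylow subgroups for three primes. A $p$-subgroup of $\GL_n(\F_q)$ has order at most $p^{n^2}$ if $p=q$, and is monomial over the algebraic closure if $p\neq q$. In both cases its elementary abelian sections have rank at most $n^2$, since $n+\log_2n!\leq n^2$. Now apply Proposition \ref{prop:oliver} with $r=6n^2$.
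\end{proof}

\subsection{Euclidean retracts}

For $G\leq\GL_n(\R)$, let $\cN$ be the family of subgroups that are virtually cyclic or neutral. It is virtually closed.

\begin{thm}\label{thm:ER}
Every finitely generated discrete subgroup $G\leq\GL_n(\R)$ acts on a Euclidean retract $Y$ with isotropy groups in $\cN$ and $\cN\eqasdim G\times Y<\infty$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:index} we may assume that $G$ is neat. There are countably many subgroups $H$ as in Lemma \ref{lem:quotients}. Let $(Y_j)$ be a sequence containing a complex provided by that lemma for each of them, completed by one-point complexes if necessary. Let $D$ be the space given by Theorem \ref{thm:flow}.

The numbers $\log|\lambda|$, for all eigenvalues $\lambda$ of elements of $G$, generate a countable subfield of $\R$. Choose $c_1,\dots,c_n\in\R$ such that $1,c_1,\dots,c_n$ are linearly independent over this field, and put $\beta=\sum_jc_j\beta_j$. Since $\beta$ is a cocycle and the two actions on $D$ commute, the formula
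\[g\cdot(x,\xi)=\big(gx,\ \phi_{\beta(g,x)}(g\xi)\big)\]
defines an action of $G$ on the Euclidean retract $Y=\bX\times D$. In view of Theorem \ref{thm:isotropy}, it remains to show that the isotropy group $H$ of a point $(x,\xi)$ belongs to $\cN$.

The group $H$ is conjugate to a discrete subgroup of an amenable group $P=ANK$. It is therefore solvable, by the Tits alternative and neatness. Being a discrete solvable linear group, it is polycyclic \cite[Chapter III]{Rag}.

If $\xi$ is fixed by the flow, then $H\leq G_\xi$, so $H$ has a fixed point in every $Y_j$. By the choice of these complexes, $H$ is cyclic or unipotent.

Otherwise $\xi$ moves and has a finite $G$-orbit. Let $g\in H$, and choose $k\geq1$ with $g^k\xi=\xi$. Then $\phi_{k\beta(g,x)}$ fixes $\xi$, so $\beta(g,x)\in\Q$. By Lemma \ref{lem:satake}(c) and the choice of the $c_j$, all $\beta_j(g,x)$ vanish, and all eigenvalues of $g$ have modulus one. Thus $H$ is conjugate to a discrete subgroup of $NK$. So it is a polycyclic group of polynomial growth, hence virtually nilpotent, hence neutral.
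\end{proof}

\begin{cor}\label{cor:ER}
A group $G$ acts on a Euclidean retract $Y$ with virtually cyclic isotropy groups and $\vcyc\eqasdim G\times Y<\infty$ in each of the following cases:
\begin{enumerate}[label={(\alph*)}]
\item $G$ is a finitely generated discrete subgroup of $\GL_n(\R)$ consisting of semisimple matrices;
\item $G$ is a uniform lattice in a connected semisimple Lie group with finite centre;
\item $G$ virtually embeds in a finitely generated right-angled Artin group.
\end{enumerate}
\end{cor}
\begin{proof}
Ad (a). A semisimple matrix whose eigenvalues have modulus one generates a relatively compact group. So neutral subgroups of $G$ are torsion, and they are finite because $G$ is virtually torsion-free. Thus $\cN=\vcyc$.

Ad (b). The adjoint representation has finite kernel, and the image of $G$ is a uniform lattice in the adjoint group. Its elements have closed conjugacy classes, so they are semisimple. Apply (a) to the image and pull the action back.

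Ad (c). The conclusion passes to subgroups and, by Lemma \ref{lem:index}, to overgroups of finite index. By \cite{DJ} it is therefore enough to treat a finitely generated right-angled Coxeter group. We use an argument of Agol, see \cite{Dou}. For $\theta\geq1$, consider the symmetric matrix with ones on the diagonal, $0$ for each pair of distinct commuting generators, and $-\theta$ elsewhere. The associated Tits--Vinberg reflection representation is faithful. For $\theta=(1+\sqrt2)^k$ it is defined over $\Z[\sqrt2]$, and for large $k$ its Galois conjugate preserves a positive definite form. Restriction of scalars gives a faithful representation by semisimple integer matrices, and (a) applies.
\end{proof}

Case (c) includes all finitely generated Coxeter groups, by \cite{HW}.

\subsection{Absolute retracts}

Let $a(G)$ be the least value of $\mult_\vcyc(Y)$ over all actions of $G$ on compact ARs $Y$. The product of a compact AR and the Hilbert cube is a Hilbert cube \cite{Cha}, so this value is attained on the Hilbert cube. If $G'\to G$ has finite kernel, then $a(G')\leq a(G)$. By Lemma \ref{lem:index}, finiteness of $a$ passes to overgroups of finite index. Coinduction also gives a counterpart of the transitivity principle for the Farrell--Jones conjecture.

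\begin{lem}\label{lem:transitivity}
If $G$ acts on a compact AR $Y$, then
\[a(G)\leq\mult_\cF(Y)\cdot\sup_{H\in\cF}a(H).\]
\end{lem}
\begin{proof}
Assume that the right-hand side is finite. For each $S$ choose an $S$-long $\cF$-system $(U_\lambda)$ of multiplicity at most $\mult_\cF(Y)$. By compactness there are $\lambda_1,\dots,\lambda_k$ such that every $S\times\{y\}$ lies in some $U_{\lambda_i}$. Discard the indices outside the orbits of the $\lambda_i$. Intersect each remaining $U_\lambda$ with the union of the sets $gS\times Y$ over all $g$ such that $g\lambda_i=\lambda$ for some $i$. The system is still $S$-long, and now $U_\lambda\subseteq G_\lambda T_\lambda\times Y$ for a finite set $T_\lambda\subseteq G$.

Only countably many stabilisers $H=G_\lambda$ occur as $S$ varies. For each of them choose a compact AR $Y_H$ realising $a(H)$. Then
\[Y'=Y\times\prod_H\Map_H(G,Y_H)\]
is a compact AR with a $G$-map to $Y$ and with $H$-maps to the spaces $Y_H$.

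Fix $S$ and one index $\lambda$ from each orbit. Put $H=G_\lambda$ and choose an $H$-map $\tau\colon G\to H$. There is a finite $S'\subseteq H$ with $\tau(gS)\subseteq\tau(g)S'$ for $g\in HT_\lambda$. Pull an $S'$-long $\vcyc$-system of multiplicity at most $a(H)$ back from $H\times Y_H$ to $G\times Y'$, and intersect its members with the preimage of $U_\lambda$. The $G$-translates of all these sets form an $S$-long $\vcyc$-system with the stated multiplicity.
\end{proof}

\begin{thm}\label{thm:AR}
The number $a(G)$ is finite in each of the following cases:
\begin{enumerate}[label={(\alph*)}]
\item $G$ is a finitely generated discrete subgroup of $\GL_n(\R)$;
\item $G=G_1\times G_2$, where $a(G_1)$ and $a(G_2)$ are finite;
\item $G$ is the mapping class group of a closed oriented surface of genus $g$ with $p$ punctures.
\end{enumerate}
\end{thm}
\begin{proof}
By Corollary \ref{cor:ER}, $a(\Z^2)<\infty$.

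Ad (a). Let $U$ be a finitely generated torsion-free nilpotent group of Hirsch length $h$. If $U$ is cyclic, then $a(U)=1$. Otherwise $U$ surjects onto $\Z^2$, and preimages of cyclic subgroups have smaller Hirsch length. By Lemma \ref{lem:transitivity} and induction, $a(U)\leq a(\Z^2)^h$.

We may assume that $G$ is neat. Then every member of $\cN$ is a discrete torsion-free nilpotent group. It is finitely generated, and its Hirsch length is at most $n^2$, because it acts freely and properly on the contractible manifold $\GL_n(\R)/\mathrm O(n)$. Combine Theorem \ref{thm:ER} with Lemma \ref{lem:transitivity}.

Ad (b). Products of systems show that $G$ acts on a compact AR $Y$ with $\mult_\cF(Y)<\infty$, where $\cF$ consists of the subgroups of products $V_1\times V_2$ of virtually cyclic subgroups. Every virtually cyclic group maps with finite kernel to the infinite dihedral group $D_\infty$. So $a(H)\leq a(D_\infty\times D_\infty)<\infty$ for all $H\in\cF$, and Lemma \ref{lem:transitivity} applies.

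Ad (c). We use induction on $3g+p$. If $3g+p\leq3$, the group is finite or $\mathrm{SL}_2(\Z)$. Otherwise it acts on the Thurston compactification $Y$ of Teichm\"uller space, which is a closed ball. Bartels and Bestvina \cite{BB} proved that $\mult_\cF(Y)<\infty$, where $\cF$ consists of the subgroups that are virtually cyclic or virtually fix an essential simple closed curve.

Replace $G$ by a torsion-free subgroup of finite index whose elements fix all their periodic curves \cite{Iva}. There are finitely many orbits of curves, so by Lemma \ref{lem:transitivity} it suffices to show that $a(G_c)<\infty$ for the stabiliser of a curve $c$. Cutting along $c$ maps a finite-index subgroup of $G_c$, with cyclic kernel, to a product of at most two mapping class groups with smaller $3g+p$. By induction and (b), $a$ is finite for this product. The preimage of a virtually cyclic subgroup is torsion-free and virtually abelian of rank at most two. It therefore embeds in the fundamental group of the Klein bottle, for which $a$ is finite. One more application of Lemma \ref{lem:transitivity} completes the proof.
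\end{proof}

\subsubsection*{Remarks}

We do not know whether the Hilbert cube in Theorem B can be replaced by a Euclidean retract, even for $\GL_3(\Z)$. The obstacle for our method is distortion. A continuous real cocycle over a compact space vanishes on the distorted elements of isotropy groups, so such elements cannot drive the flow on $D$. We also do not settle Bartels' question for general CAT(0) groups, since Lemma \ref{lem:quotients} needs finite quotients.

Virtually polycyclic groups satisfy the Farrell--Jones conjecture \cite{BFL}. By the criterion quoted in the introduction and the transitivity principle, Theorem \ref{thm:ER} therefore implies the conjecture for all finitely generated discrete subgroups of $\GL_n(\R)$. For lattices this is known from \cite{BFL,KLR}.

\appendix
\section{Oliver complexes of bounded dimension}\label{s:oliver}

Oliver \cite{Ol75} proved that a finite group $H$ acts without a fixed point on some finite contractible complex unless it has subgroups $H_1\trianglelefteq H_2\trianglelefteq H$ such that $H_1$ and $H/H_2$ have prime power order and $H_2/H_1$ is cyclic. A group with such subgroups has non-cyclic Sylow subgroups for at most two primes.

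Winges \cite{Win} bounded the dimension of these complexes in terms of the length of chains of subgroups. That length is unbounded for the groups $\GL_n(\F_q)$, so we need a bound in terms of rank. The construction follows Oliver's, including the use of the join from \cite{Ol96}. The additional point is the vanishing statement \eqref{eq:vanishing}.

\begin{prop}\label{prop:oliver}
Let $F$ be a finite group whose elementary abelian sections have rank at most $r$. Let $H\leq F$ have non-cyclic Sylow subgroups for at least three primes. Then there is a finite contractible simplicial $F$-complex of dimension at most $2r+6$ on which $H$ has no fixed point.
\end{prop}
\begin{proof}
We work with finite $F$-CW complexes; each is equivariantly homotopy equivalent to a finite simplicial one of the same dimension. Coinducing Oliver's complex from $H$ gives a finite contractible $F$-complex $Y$ with $Y^H=\emptyset$.

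We will use the following standard fact.
\begin{itemize}
\item[$(*)$] Let a finite group $W$ act on a finite complex whose reduced $\F_p$-homology is concentrated in one degree. If the fixed sets of all non-trivial $p$-subgroups are $\F_p$-acyclic, then this homology is a projective $\F_pW$-module.
\end{itemize}
Indeed, the singular set of a non-trivial Sylow $p$-subgroup is $\F_p$-acyclic. Over that subgroup, the module is thus the only homology of a bounded complex of free modules, so it is free.

\emph{Subgroups not of prime power order.} Consider the orbits of cells $F/L\times D^i$ of $Y$ such that $|L|$ has at least two prime divisors. Replace each by $F/L$ if $i$ is even, and by $F/L\times(S^1\vee S^1)$ if $i$ is odd. Let $Z$ be the disjoint union of these graphs. Then $Z^H=\emptyset$, and
\begin{equation}\label{eq:euler}
\chi(Z^L)=\chi(Y^L)\quad\text{whenever $|L|$ has at least two prime divisors.}
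\end{equation}
From now on we attach only cells whose isotropy groups are trivial or of prime power order, so both properties persist. We keep the name $Z$.

\emph{Subgroups of prime power order.} Go through the conjugacy classes of non-trivial $p$-subgroups $L$, for all primes $p$, in order of decreasing size. We make $Z^L$ acyclic over $\F_p$ by attaching cells $F/L\times D^i$ with $i\leq r+2$. Put $W=N_F(L)/L$. By the earlier steps, the fixed sets in $Z^L$ of the non-trivial $p$-subgroups of $W$ are $\F_p$-acyclic. We claim that, before the new cells are attached,
\begin{equation}\label{eq:vanishing}
H_i(Z^L;\F_p)=0\quad\text{for }i\geq r+2.
\end{equation}

Let $\cA(W)$ be the order complex of the poset of non-trivial elementary abelian $p$-subgroups of $W$. Its dimension is less than $r$. Consider the subcomplex
\[T=\bigcup_\sigma\sigma\times\cA(W_\sigma)\subseteq Z^L\times\cA(W),\]
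where $\sigma$ runs over the open cells of $Z^L$ and $W_\sigma$ is the stabiliser. Its fibre over an open simplex $Q_0<\dots<Q_j$ of $\cA(W)$ is the $\F_p$-acyclic complex $(Z^L)^{Q_j}$. So $H_i(T;\F_p)=0$ for $i\geq r$.

If $\dim\sigma\geq2$, the isotropy group of $\sigma$ in $F$ is a $p$-group properly containing $L$. Then $W_\sigma$ is a non-trivial $p$-group, and $\cA(W_\sigma)$ is contractible \cite{Qui}. Let $Z_1$ be the $1$-skeleton of $Z^L$ and $T_1$ its preimage in $T$. It follows that $H_*(T,T_1;\F_p)\cong H_*(Z^L,Z_1;\F_p)$. As $\dim T_1\leq r$, these groups vanish in degrees at least $r+2$. This proves \eqref{eq:vanishing}.

Attach cells $F/L\times D^i$ with $i\leq r+1$ to make $Z^L$ an $r$-connected complex. By \eqref{eq:vanishing}, its only reduced $\F_p$-homology is now $M=H_{r+1}(Z^L;\F_p)$, which is projective by $(*)$. Let $w\in W$ be a non-trivial element of order prime to $p$, and let $L'$ be the preimage of $\langle w\rangle$ in $N_F(L)$. By Smith theory $Y^L$ is $\F_p$-acyclic, hence $\Q$-acyclic. The Lefschetz formula and \eqref{eq:euler} give $\chi(Z^{L'})=\chi(Y^{L'})=1$. The Brauer character of $M$ at $w$ equals $\pm(\chi(Z^{L'})-1)$, so it vanishes. A projective module whose Brauer character vanishes away from the identity is free. By the Hurewicz theorem, a basis of $M$ is represented by spheres. Attaching cells $F/L\times D^{r+2}$ along them makes $Z^L$ acyclic over $\F_p$.

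\emph{The trivial subgroup.} Attach free cells to make $Z$ an $(r+1)$-connected complex of dimension at most $r+2$. The group $P=H_{r+2}(Z;\Z)$ is free abelian, and by $(*)$ the module $P/pP$ is projective over $\F_pF$ for every $p$. So $P$ is projective over $\Z F$ \cite{Rim}. By Swan's theorem \cite{Swa} it is locally free. Thus it embeds in a free module $\Phi$ with finite quotient $C$, and $P/mP\cong\Phi/m\Phi$ for every $m\geq1$. In particular $C\otimes P\cong C\otimes\Phi$, where tensor products are taken over $\Z$ and carry the diagonal action. Schanuel's lemma gives
\[(P\otimes P)\oplus(\Phi\otimes\Phi)\cong(P\otimes\Phi)\oplus(\Phi\otimes P).\]
The three terms involving $\Phi$ are free, so $P\otimes P$ is stably free.

The join $Z*Z$ has no $H$-fixed point. It is $(2r+4)$-connected and has dimension at most $2r+5$, and $H_{2r+5}(Z*Z;\Z)=P\otimes P$. Attach free orbits of $(2r+5)$-cells by constant maps to make this module free, and then free orbits of $(2r+6)$-cells along a basis. The resulting complex is contractible.
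\end{proof}

\end{document}
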